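\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbf H}
\newcommand{\Rel}{\mathcal R}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}
\title[Small cancellation quotients of CAT$(-1)$ groups]{Small cancellation quotients of CAT$(-1)$ groups are CAT$(-1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a group acting geometrically on a $\CAT(-1)$ space keeps this property when one adds long relators whose overlaps are at most a small fixed fraction of their length. In particular, in the torsion-free case its random quotients at small positive density are $\CAT(-1)$. The proof pulls the axes of the relators apart inside a twisted product with infinite-dimensional hyperbolic space.
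\end{abstract}

\maketitle

\section*{Introduction}

Small cancellation over a hyperbolic group was proposed by Gromov \cite{Gro87} and developed in \cite{Ols,Del,DG}, among others. One chooses long elements whose axes overlap only along comparatively short segments, and one kills them. The quotient is again hyperbolic. The arguments are coarse, so if the original group acts geometrically on a $\CAT(-1)$ space, the curvature bound is lost along the way. No general principle can restore it afterwards: there is a hyperbolic group with no geometric action on a $\CAT(0)$ space \cite{OAI}.

In this note we prove that the curvature bound can be kept, for every $\CAT(-1)$ group and for overlaps that are linear in the length of the relators. Linear overlaps are unavoidable for random quotients at positive density, and our result applies to these.

Earlier results of this kind need either a combinatorial structure on the space or disjoint axes. For free groups, Brown \cite{Bro}, carrying out an idea of Gromov \cite{Gro01}, showed that uniformly $C'(1/6)$ groups are $\CAT(-1)$, by folding the relator discs along their common pieces. Martin \cite{Mar} treats graphs of groups in a similar way. Wise's cubical small cancellation theory produces $\CAT(0)$ quotients of cubulated groups, and Futer--Wise \cite{FW} use it to cubulate random quotients of cubulated hyperbolic groups at low density. These methods need an action on a tree or a cube complex. They say nothing about, for instance, cocompact lattices in $\mathrm{Sp}(n,1)$, $n\geq2$, which have property (T). In the Riemannian setting one can cone off cusps or totally geodesic boundary components, provided that they have disjoint embedded neighbourhoods of definite size \cite{FM,KM}.

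The general case falls between the two. In a tree, two axes that come close share a segment, and there is something to fold. In a general $\CAT(-1)$ space they may be exponentially close without meeting. Then they have no common segment to fold along, and there is no room between them for a cone. We deal with this by changing the space so that the axes become uniformly separated. For a tree, one can see such a separation in the actions on infinite-dimensional hyperbolic space of Burger--Iozzi--Monod \cite{BIM}. Our construction is a substitute for those actions. To bound its curvature we adapt the minimal disc method that Lytchak--Stadler \cite{LS1,LS2} developed for conformal changes of singular spaces.

The constant in our theorem depends on the action, and we obtain no bound on the dimension of the new space. We do not know whether the admissible ratio between overlap and length can be taken to be an absolute constant.

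\subsection*{Statement of the theorem}
A group is \emph{$\CAT(-1)$} if it acts geometrically (properly and cocompactly, by isometries) on a proper $\CAT(-1)$ space. Let $G$ act in this way on $X$. An element $r\in G$ of infinite order has a unique axis $A_r\subset X$ and a translation length $|r|_X>0$. A \emph{relator family} is a union $\Rel$ of finitely many conjugacy classes of such elements. Writing $N_R$ for the closed $R$-neighbourhood, and setting $\diam\emptyset=0$, put
\[
T(\Rel)=\min_{r\in\Rel}|r|_X,\qquad
\Lambda(\Rel)=\sup_{r,s\in\Rel,\ s\neq r^{\pm1}}\diam\bigl(N_1(A_r)\cap N_1(A_s)\bigr).
\]

\begin{thm}\label{thm:main}
Let $G$ act geometrically on a proper $\CAT(-1)$ space $X$. There exists $\varepsilon>0$ such that $G/\ncl{\Rel}$ is $\CAT(-1)$ for every relator family $\Rel$ with
\[
\Lambda(\Rel)+1\leq\varepsilon\,T(\Rel).
\]
\end{thm}

The group may have torsion, the relators may be proper powers, and there is no restriction on their number.

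\begin{cor}\label{cor:random}
Let $G$ be a non-elementary torsion-free $\CAT(-1)$ group, and let $B_n$ be the ball of radius $n$ in a word metric on $G$. There exists $d_0>0$ with the following property. For $0\le d<d_0$, the quotient of $G$ by $\lfloor|B_n|^d\rfloor$ independent uniformly random elements of $B_n$ is $\CAT(-1)$ with probability tending to $1$ as $n\to\infty$.
\end{cor}

\begin{remark}
This is the density model for random quotients. Their hyperbolicity, up to density $1/2$, is the subject of Ollivier's work \cite{Oll}.
\end{remark}

\subsection*{Outline of proof}
Fix a $G$-invariant net $P\subset X$. We attach to each $p\in P$ a new coordinate $m_p\geq0$, and we make it slightly cheaper to move in $X$ near $p$ when $m_p$ is large. Together, the $m_p$ are coordinates on a hyperbolic space of very small curvature $-\kappa^2$. The resulting space is still negatively curved. Along a geodesic, the coordinate $m_p$ starts to grow about $1/\kappa$ units of time before the geodesic passes $p$, and takes as long to decay. Hence each point of an axis records a segment of that axis of length about $1/\kappa$. If overlaps are shorter than $1/\kappa$, then different axes carry different records, and they stay at distance of order $1/\kappa$. After rescaling by $\kappa$, the axes are uniformly separated and the relators have length of order $T/\Lambda$. When this ratio is large, we can cap them off with negatively curved discs.

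\section{Notation and background}\label{sec:background}

We write $|x'|$ for the metric speed of a Lipschitz path $x$, and $\Delta$ for the Laplacian. We use the Morse lemma, Reshetnyak's gluing theorem and the Cartan--Hadamard theorem freely, see \cite{BH}. In a $\CAT(-1)$ space, a segment with endpoints in $N_R(A)$, where $A$ is a line, lies in $N_1(A)$ except within bounded distance of its endpoints. So there is a constant $C_R$ such that for all lines $A,A'$,
\begin{equation}\label{eq:radius}
\diam\bigl(N_R(A)\cap N_R(A')\bigr)\leq\diam\bigl(N_1(A)\cap N_1(A')\bigr)+C_R .
\end{equation}
We also need the following four results.

\smallskip
\noindent(I) \emph{Four-point criterion} \cite[II.1.11]{BH}. Let $k\le0$. A complete length space is $\CAT(k)$ if and only if, for every cyclically ordered quadruple of its points, there is a quadruple in the plane of curvature $k$ with the same four sides and with diagonals at least as long.

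\smallskip
\noindent(II) \emph{Minimal discs} \cite{Mes,LW,LS2}. Let $\Gamma$ be a rectifiable Jordan curve in a proper $\CAT(-1)$ space. There is a continuous map $u$ of the closed unit disc which parametrizes $\Gamma$ weakly monotonically on the boundary, and which is harmonic, locally Lipschitz and conformal in the interior. Its conformal factor $\lambda$, the speed of $u$ in unit directions, can be chosen so that $\log\lambda$ is subharmonic and $\Delta\log\lambda\geq\lambda^2$ as distributions. Moreover, Lipschitz convex functions pull back under harmonic maps to subharmonic functions, and the distance between two harmonic maps is subharmonic \cite{KS,LS2}.

\smallskip
\noindent(III) \emph{Conformal changes} \cite{LS2}. Let $W$ be a complete $\CAT(-1)$ space. Let $f\colon W\to\R$ be bounded and Lipschitz, with $f''\geq-1/8$ along unit speed geodesics. Then the length space $e^f\cdot W$ has curvature bounded above by a negative constant.

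\smallskip
\noindent(IV) \emph{Developability} \cite[III.$\mathcal G$.2.15]{BH}. A connected, Hausdorff, complete groupoid of local isometries (an orbispace) of curvature at most $k\leq0$ is equivalent to the action of its fundamental group on a complete $\CAT(k)$ space.

\smallskip
The next lemma will reduce our curvature estimate to a smooth computation.

\begin{lem}\label{lem:surface}
Let $X$ be a proper $\CAT(-1)$ space, let $(x_i)_{i\in\mathbb Z/n}$ be points of $X$, let $P_0\subset X$ be finite, and let $\eta>0$. There are a complete simply connected Riemannian surface $\Omega$ of curvature $\leq-1/2$, a $1$-Lipschitz map $\pi\colon\Omega\to X$, points $z_i\in\Omega$ and smooth functions $(h_p)_{p\in P_0}$ on $\Omega$ such that
\begin{enumerate}
\item $d(\pi z_i,x_i)\leq\eta$ and $d(z_i,z_{i+1})\leq d(x_i,x_{i+1})+\eta$;
\item $\Delta h_p\geq0$, $|\nabla h_p|\leq2$ and $|h_p-d(\pi(\cdot),p)|\leq\eta$.
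\end{enumerate}
\end{lem}

\begin{proof}
Let $W$ be the warped product with base $\mathbb H^2$ and fibre $X$, whose warping function is $\cosh$ of the distance to a base point. It is a proper $\CAT(-1)$ space \cite{AB}. It contains $X$ as a convex subset, and the projection $\mathrm{pr}\colon W\to X$ is $1$-Lipschitz. Run along the geodesic polygon with vertices $x_i$ while going once around a tiny circle about the base point. This gives a rectifiable Jordan curve $\Gamma\subset W$ which is as close to the polygon as we wish, both in position and in the length of each side. Let $u,\lambda$ be given by (II). The distance to $X$ is convex, so $u$ stays as close to $X$ as $\Gamma$ does.

The function $d(u(z),u(e^{i\vartheta}z))$ is subharmonic, and its integral over the unit circle is at most $\vartheta$ times the length of $\Gamma$. Letting $\vartheta\to0$, we see that the image of each circle $|z|=a<1$ is no longer than $\Gamma$. By lower semicontinuity of length, as $a\to1$ the length of each arc converges to that of the corresponding arc of $\Gamma$. We can therefore choose $a$, and points $z_i$ on this circle, such that $u(z_i)$ is close to $x_i$ and the integral of $\lambda$ from $z_i$ to $z_{i+1}$ is close to $d(x_i,x_{i+1})$.

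Fix $a<a'<1$, and let $\Omega$ be the open disc of radius $a'$. Let $\lambda_\delta$ be the exponential of a radial mollification of $\log\lambda$ at scale $\delta$. It is smooth and positive on $\overline\Omega$, and it decreases to $\lambda$ as $\delta\to0$. Jensen's inequality gives $\Delta\log\lambda_\delta\geq\lambda_\delta^2$. Let $\lambda_\Omega$ be the density of the complete metric of curvature $-1$ on $\Omega$, and give $\Omega$ the complete metric
\[
(\mu_1+\mu_2)|dz|^2,\qquad \mu_1=\lambda_\delta^2,\quad\mu_2=\delta\lambda_\Omega^2 .
\]
Since $\Delta\log\mu_j\geq2\mu_j$, convexity of $(s,t)\mapsto\log(e^s+e^t)$ gives
\[
\Delta\log(\mu_1+\mu_2)\geq 2\,\frac{\mu_1^2+\mu_2^2}{\mu_1+\mu_2}\geq\mu_1+\mu_2 .
\]
So the curvature is at most $-1/2$. As $\lambda\le\lambda_\delta$, the map $\pi=\mathrm{pr}\circ u$ is $1$-Lipschitz, and (1) holds for small $\delta$.

The function $d_W(u(\cdot),p)$ is subharmonic and uniformly close to $d(\pi(\cdot),p)$. Its Euclidean gradient is bounded by $\lambda_\delta$. Mollifying it at a scale much smaller than $\delta$ gives $h_p$.
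\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

The theorem follows from two propositions. For an action on a $\CAT(-1)$ space $Y$, we denote the axis of $r$ in $Y$ by $\ell_r$.

\begin{prop}\label{prop:separate}
Let $G$ act geometrically on a proper $\CAT(-1)$ space $X$. There are $R\geq1$ and $\rho\in(0,1]$ such that, for every $\kappa\in(0,1/4]$, the group $G$ acts geometrically on a proper $\CAT(-1)$ space $Y$ with the following properties. For all $r,s\in G$ of infinite order:
\begin{enumerate}
\item $|r|_Y\geq\kappa|r|_X/2$;
\item if $\diam(N_R(A_r)\cap N_R(A_s))\leq1/\kappa$, then $d_Y(\ell_r,\ell_s)\geq\rho$.
\end{enumerate}
\end{prop}

\begin{prop}\label{prop:fill}
For every $\rho\in(0,1]$ there is $L$ with the following property. Let $G$ act geometrically on a proper $\CAT(-1)$ space $Y$. Let $\Rel$ be a relator family with $|r|_Y\geq L$ for all $r\in\Rel$, and with $d_Y(\ell_r,\ell_s)\geq\rho$ for all $r,s\in\Rel$ such that $s\neq r^{\pm1}$. Then $G/\ncl{\Rel}$ is $\CAT(-1)$.
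\end{prop}

Indeed, take $R,\rho$ from Proposition~\ref{prop:separate}, take $L$ from Proposition~\ref{prop:fill}, and set $1/\kappa=(C_R+4)(\Lambda(\Rel)+1)$. By \eqref{eq:radius}, the axes of the relators are $\rho$-separated in $Y$. Their translation lengths in $Y$ are at least $\kappa T(\Rel)/2\geq1/(2\varepsilon(C_R+4))$, which exceeds $L$ for small $\varepsilon$. This proves Theorem~\ref{thm:main}.

We prove Proposition~\ref{prop:separate} in \S\S\ref{ss:space}--\ref{ss:axes} and Proposition~\ref{prop:fill} in \S\ref{ss:fill}.

\subsection{A twisted product}\label{ss:space}
Let $P\subset X$ be a finite union of orbits with $N_1(P)=X$. Let $N$ be the largest number of points of $P$ in a ball of radius $4$. Fix a smooth non-increasing function $\psi\colon\R\to[0,1]$, equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$, whose square root is smooth. Set $\chi_p(x)=\psi(d(x,p))$ for $p\in P$.

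We will choose a small constant $\beta>0$, with $\beta N\leq1/100$, depending only on $N$ and $\psi$. In particular, \emph{$\beta$ does not depend on $\kappa$}.

Let $\HH$ be the hyperbolic space of curvature $-\kappa^2$ modelled on $\ell^2(P)$. Its points are $y=(y_0,(m_p)_{p\in P})$ with $y_0=(1+\sum m_p^2)^{1/2}$, and its metric is $g_\HH=\kappa^{-2}(\sum dm_p^2-dy_0^2)$. Let $o=(1,0)$. We have
\[
\Hess y_0=\kappa^2y_0\,g_\HH,\qquad\Hess m_p=\kappa^2m_p\,g_\HH,
\]
\[
\langle\nabla m_p,\nabla m_q\rangle=\kappa^2(\delta_{pq}+m_pm_q),\qquad
\langle\nabla y_0,\nabla m_p\rangle=\kappa^2y_0m_p,\qquad
|\nabla y_0|^2=\kappa^2(y_0^2-1).
\]
Put $t_p=m_p/\sqrt\kappa$, and define functions on $X\times\HH$ by
\[
B=\sum_p\chi_p(x)(1-e^{-t_p}),\qquad E=\sum_p\chi_p(x)\,t_pe^{-t_p},\qquad F=y_0-\beta B .
\]
Consider the closed convex set
\[
K=\{y\in\HH:\ y_0\leq2\text{ and }m_p\geq0\text{ for all }p\}.
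\]
On $X\times K$ we have $0\leq E\leq B\leq N$, so $0.9\leq F\leq2$. Taking derivatives in the variable $y$, we find
\begin{align}
\langle\nabla F,\nabla m_p\rangle&=\kappa^2(y_0-\beta E)\,m_p-\beta\kappa^{3/2}\chi_pe^{-t_p},\label{eq:gradm}\\
\langle\nabla F,\nabla y_0\rangle&=\kappa^2(y_0^2-1-\beta y_0E),\label{eq:grady}\\
\Hess F&=\kappa^2(y_0-\beta E)\,g_\HH+\beta Q,\qquad Q:=\sum_p\chi_pe^{-t_p}\,dt_p^2 .\label{eq:hess}
\end{align}
Note that $y_0-\beta E\geq F$ on $X\times K$.

Let $Z$ be $X\times K$ with the length metric in which a Lipschitz path $(x,y)$ has length
\[
\int\sqrt{F(x,y)^2|x'|^2+|y'|^2}\,dt .
\]
This metric is bi-Lipschitz to the product metric, so it is complete. The projection to $\HH$ is $1$-Lipschitz, and $d_Z\geq0.9\,d_X$. The group $G$ acts on $\HH$ by permuting coordinates, and its diagonal action on $Z$ is isometric.

\begin{lem}\label{lem:cat}
If $\beta$ is small enough, then $Z$ is $\CAT(-\kappa^2/2)$ for every $\kappa\in(0,1/4]$.
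\end{lem}

\begin{proof}
We first treat a smooth model. Let $P_0\subset P$ be finite, and let $\Omega,\pi,h_p$ be as in Lemma~\ref{lem:surface} with $\eta\leq1$. Let $\HH_0\subset\HH$ be the finite-dimensional subspace on which $m_p=0$ for $p\notin P_0$, and let $K_0=K\cap\HH_0$. Define $B,E,F,Q$ on $\Omega\times\HH_0$ by the formulas above, with $\psi(h_p)$ in place of $\chi_p$. At each point, at most $N$ of the functions $\psi(h_p)$ are non-zero, and \eqref{eq:gradm}--\eqref{eq:hess} still hold. Give a neighbourhood of $M=\Omega\times K_0$ the Riemannian metric $F^2g_\Omega+g_\HH$. We claim that $M$ is $\CAT(-\kappa^2/2)$.

Put $\phi=\log F$. The leaves $\{z\}\times\HH_0$ are totally geodesic with flat normal bundle, and the leaves $\Omega\times\{y\}$ are umbilical. Let $e_1,e_2$ be an orthonormal frame of the latter. Write a bivector as
\[
\omega=\omega_0+e_1\wedge V_1+e_2\wedge V_2+s\,e_1\wedge e_2,
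\]
with $\omega_0\in\bigwedge^2T\HH_0$ and $V_i\in T\HH_0$. Let $\mathcal C$ be the quadratic form on bivectors that gives the sectional curvature. By the Gauss, Codazzi and Jacobi equations,
\begin{multline*}
\mathcal C(\omega)=-\kappa^2|\omega_0|^2-\sum_i\frac{\Hess F(V_i,V_i)}{F}
+s^2\,\frac{K_\Omega-\Delta_\Omega\phi-|\nabla F|^2}{F^2}\\
\pm2s\bigl(e_2(V_1\phi)-e_1(V_2\phi)\bigr).
\end{multline*}
Here $K_\Omega$, $\Delta_\Omega$ and, below, $\nabla_\Omega$ refer to $g_\Omega$, while $\nabla$ and $\Hess$ refer to $g_\HH$.

We estimate the terms on $M$, writing $C$ for constants that depend only on $N$ and $\psi$. Since $\psi'\leq0$, $\Delta h_p\geq0$ and $\sqrt\psi$ is Lipschitz,
\[
\Delta_\Omega\psi(h_p)\leq C,\qquad|\nabla_\Omega\psi(h_p)|^2\leq C\psi(h_p).
\]
The coefficients $1-e^{-t_p}$ lie in $[0,1]$. Hence $\Delta_\Omega F\geq-C\beta$ and $|\nabla_\Omega F|\leq C\beta$, so that $\Delta_\Omega\phi\geq-C\beta$. For small $\beta$ the coefficient of $s^2$ is therefore at most $-1/10$. By \eqref{eq:hess},
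\[
\frac{\Hess F}{F}\geq\kappa^2g_\HH+\frac\beta2\,Q .
\]
For $V\in T\HH_0$, the Cauchy--Schwarz inequality gives
\[
|\nabla_\Omega(VF)|=\beta\,\Bigl|\sum_pe^{-t_p}\,dt_p(V)\,\nabla_\Omega\psi(h_p)\Bigr|\leq C\beta\sqrt{Q(V)}
\]
and $|VF|\leq2\kappa|V|+C\beta\sqrt{Q(V)}$. As $\nabla_\Omega(V\phi)=\nabla_\Omega(VF)/F-(VF)\nabla_\Omega F/F^2$, we get
\[
|\nabla_\Omega(V\phi)|^2\leq C\beta^2\bigl(Q(V)+\kappa^2|V|^2\bigr).
\]
So the last term of $\mathcal C(\omega)$ is at most $s^2/20+C\beta^2\sum_i(Q(V_i)+\kappa^2|V_i|^2)$. We now fix $\beta$ so small that $C\beta\leq1/2$ as well. Then
\[
\mathcal C(\omega)\leq-\kappa^2|\omega_0|^2-\frac{\kappa^2}2\sum_i|V_i|^2-\frac{s^2}{20}\leq-\frac{\kappa^2}2|\omega|^2 .
\]

Next we check the boundary of $M$. In the twisted metric, the Hessian of a function $\theta(y)$ is $\Hess\theta+F\langle\nabla F,\nabla\theta\rangle g_\Omega$. By \eqref{eq:gradm}, for $\theta=m_p$ this is negative semidefinite along the hypersurface $m_p=0$. By \eqref{eq:grady}, for $\theta=y_0$ it is positive definite along $y_0=2$, near $M$. So $M$ is an intersection of locally convex domains \cite{Bis}. It is also complete and simply connected, and the claim follows from the Cartan--Hadamard theorem.

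Finally we verify criterion (I) in $Z$. Let $a_1,\dots,a_4\in Z$ and let $\eta>0$ be small. In this paragraph, implicit constants may depend on $\kappa$ and the $a_j$. Join the $a_j$ cyclically by almost shortest paths and subdivide these finely. Move the subdivision points slightly, so that each has only finitely many non-zero coordinates $m_p$. We obtain a cyclic sequence $(x_i,y_i)_{i\in\mathbb Z/n}$ with steps of size at most $\eta$, which passes within $\eta$ of each $a_j$. We can arrange that between $a_j$ and $a_{j+1}$ the numbers
\[
\bigl(F(x_i,y_i)^2d(x_i,x_{i+1})^2+d(y_i,y_{i+1})^2\bigr)^{1/2}
\]
add up to at most $d_Z(a_j,a_{j+1})+\eta$. Let $P_0$ be the union of the supports of the $y_i$. Apply Lemma~\ref{lem:surface} with error $\eta/n$, and form $M$.

On $X\times K_0$ the function $F$ involves only the points of $P_0$. So the function $F$ on $M$ differs by $O(\eta)$ from the pull-back of $F$ under $\pi\times\mathrm{id}\colon M\to Z$, and this map is $(1+O(\eta))$-Lipschitz. Consider the four points $(z_i,y_i)\in M$ corresponding to the $a_j$. Their mutual distances are at least those of the $a_j$, minus $O(\eta)$. Joining consecutive points $(z_i,y_i)$ by geodesics in each factor, and using that $F$ is Lipschitz on $Z$, we see that their four sides are at most those of the $a_j$, plus $O(\eta)$. Now apply (I) in $M$ and let $\eta\to0$.
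\end{proof}

\subsection{Geodesics and a proper convex subspace}
Let $(x,y)$ be a unit speed geodesic in $Z$. Put $v=|y'|$ and $w=F|x'|$, so that $v^2+w^2=1$ almost everywhere.

\begin{lem}\label{lem:ode}
Along the geodesic, each $m_p$ satisfies
\[
m_p''=\kappa^2q\,m_p-S_p,\qquad S_p:=\beta\kappa^{3/2}\,\frac{w^2}{F}\,\chi_p(x)\,e^{-t_p},
\]
where $q$ is a measurable function with $1\leq q\leq2$.
\end{lem}

\begin{proof}
Keep $x$ fixed. On each compact interval, $y$ minimizes $\int F(x,y)^2|x'|^2+|y'|^2$ among paths in $K$ with the same endpoints. It also does so among nearby paths in $\HH$. Indeed, such a path can be pushed into $K$ by first replacing every coordinate $m_p$ with $|m_p|$, and then projecting radially onto $\{y_0\leq2\}$. Neither operation increases the speed. Neither increases $F$: for the first this is clear, and for the second it follows from \eqref{eq:grady}.

The first variation in the direction $\zeta\,\nabla m_p$, where $\zeta$ is a test function, therefore vanishes. This gives
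\[
m_p''=\kappa^2v^2m_p+F|x'|^2\langle\nabla F,\nabla m_p\rangle .
\]
By \eqref{eq:gradm}, this is the stated equation with $q=v^2+w^2(y_0-\beta E)/F$. Finally, $F\leq y_0-\beta E\leq2F$.
\end{proof}

The space $Z$ is not locally compact in general, so we pass to a subspace. For $z=(x,y)\in Z$, set
\[
b_p(z)=d_Z\bigl(z,(p,o)\bigr),\qquad\Psi(z)=\sum_{p\in P}m_p^2\,e^{\kappa b_p(z)},\qquad Z_1=\{\Psi\leq1\}.
\]

\begin{lem}\label{lem:core}
The set $Z_1$ is closed, convex and proper, and $G$ acts geometrically on it.
\end{lem}

\begin{proof}
The set $Z_1$ is $G$-invariant and contains $X\times\{o\}$. It is closed because $\Psi$ is lower semicontinuous.

Along a unit speed geodesic, $b_p$ is convex and $1$-Lipschitz. By Lemma~\ref{lem:ode}, in the sense of distributions,
\begin{align*}
(m_p^2e^{\kappa b_p})''&\geq e^{\kappa b_p}\Bigl(2(m_p'+\kappa b_p'm_p)^2+\bigl(2-(b_p')^2\bigr)\kappa^2m_p^2-2m_pS_p\Bigr)\\
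&\geq e^{\kappa b_p}\bigl(\kappa^2m_p^2-2m_pS_p\bigr).
\end{align*}
Since $te^{-t}\leq1/e$, we have $2m_pS_p\leq\beta\kappa^2\chi_p(x)$. If $\chi_p(x)\neq0$, then moving first $y$ to $o$ and then $x$ to $p$ shows that $\kappa b_p\leq\operatorname{arcosh}2+3\kappa$, so $e^{\kappa b_p}\leq8$. As $8\beta N\leq1$, every finite partial sum $\Psi_0$ of $\Psi$ satisfies $\Psi_0''\geq\kappa^2(\Psi_0-1)$. By the maximum principle, $Z_1$ is convex.

On $Z_1$ we have $\sum_pm_p^2e^{0.9\kappa d(x,p)}\leq1$. Hence, as $x$ ranges over a compact set, the tails of $\sum m_p^2$ are uniformly small. So the equivariant Lipschitz projection $Z_1\to X$ has compact preimages of compact sets. The remaining assertions follow.
\end{proof}

We define $Y$ to be $Z_1$ with its metric multiplied by $\kappa/\sqrt2$. It is $\CAT(-1)$ by Lemma~\ref{lem:cat}. Part (1) of Proposition~\ref{prop:separate} follows from $d_Z\geq0.9\,d_X$.

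\subsection{Separating the axes}\label{ss:axes}
We now prove part (2), working in the metric of $Z$. Let $(x,y)\colon\R\to Z_1$ be a unit speed parametrization of $\ell_r$.

First, every arc of $x$ has length at most $3$ times the distance between its endpoints. Otherwise, replace it by the geodesic of $X$ with the same endpoints, traversed with speed proportional to $|x'|$, and keep $y$. Since $0.9\leq F\leq2$, this would shorten the axis. By the Morse lemma and $r$-invariance, $x(\R)\subset N_D(A_r)$ for an absolute constant $D$. Set $R=D+3$.

The path $x$ has length at most $18$ inside the ball of radius $3$ about $p$, and $w^2/F\leq|x'|$. Hence
\begin{equation}\label{eq:source}
\int_\R S_p\leq18\beta\kappa^{3/2},\qquad\sum_pS_p\leq2N\beta\kappa^{3/2}.
\end{equation}
Let $k_a(t)=e^{-a|t|}/2a$. A bounded function $m$ on $\R$ with bounded second derivative satisfies $m=k_a*(a^2m-m'')$. Taking $a=\kappa$ and $a=2\kappa$ in Lemma~\ref{lem:ode}, we obtain
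\begin{equation}\label{eq:green}
m_p=k_\kappa*\bigl(S_p-\kappa^2(q-1)m_p\bigr),\qquad k_{2\kappa}*S_p\leq m_p\leq k_\kappa*S_p .
\end{equation}
In particular,
\begin{equation}\label{eq:zero}
m_p\text{ vanishes on }\ell_r\text{ whenever }p\notin N_R(A_r).
\end{equation}

By \eqref{eq:source} and \eqref{eq:green}, we have $m_p\leq9\beta\sqrt\kappa$, so $t_p\leq1$, and $\sum_pm_p\leq2N\beta/\sqrt\kappa$. Now differentiate the first formula in \eqref{eq:green}. Since $\|k_\kappa'\|_\infty=1/2$ and $\|k_\kappa'\|_1=1/\kappa$, we get
\[
|m_p'|\leq18\beta\kappa^{3/2},\qquad\sum_p|m_p'|\leq4N\beta\sqrt\kappa .
\]
Thus $v^2\leq\kappa^{-2}\sum_p(m_p')^2\leq72N\beta^2\leq3/4$. It follows that $w\geq1/2$ and $1/4\leq|x'|\leq2$, and so
\[
|t-t'|/12\leq d(x(t),x(t'))\leq2|t-t'| .
\]

Fix any point of $\ell_r$ and take it to have parameter $0$. For $j=0,\dots,\lceil3/\kappa\rceil$, choose $p_j\in P$ within distance $1$ of $x(36j)$. Then $p_j\in N_R(A_r)$, and $d(p_i,p_j)\geq|i-j|$. For $|t-36j|\leq1/2$ we have $\chi_{p_j}(x(t))=1$, so $S_{p_j}(t)\geq\beta\kappa^{3/2}/8e$. All these times satisfy $|t|\leq120/\kappa$. The lower bound in \eqref{eq:green} gives
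\[
m_{p_j}(0)\geq c\,\beta\sqrt\kappa
\]
for an absolute constant $c>0$.

Suppose that $\diam(N_R(A_r)\cap N_R(A_s))\leq1/\kappa$. At most $1/\kappa+1\leq2/\kappa$ of the points $p_j$ lie in $N_R(A_s)$. So the set $J$ of the others has at least $1/\kappa$ elements. By \eqref{eq:zero}, the projection of $\ell_s$ to $\HH$ lies in the totally geodesic subspace $\{m_p=0\text{ for all }p\in J\}$. The distance from $y(0)$ to this subspace is
\[
\kappa^{-1}\operatorname{arsinh}\Bigl(\sum_{p\in J}m_p(0)^2\Bigr)^{1/2}\geq\kappa^{-1}\operatorname{arsinh}(c\beta).
\]
Therefore $d_Y(\ell_r,\ell_s)\geq\operatorname{arsinh}(c\beta)/\sqrt2$, a bound independent of $\kappa$. This proves Proposition~\ref{prop:separate}.\qed

\subsection{Capping off separated axes}\label{ss:fill}
It remains to prove Proposition~\ref{prop:fill}. This is a coning argument in the spirit of \cite{FM,KM}, with (III) in place of the Riemannian computations. Put $k=\rho/80$ and $L=8\pi/k$.

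For $r\in\Rel$ and $g\in\Stab(\ell_r)$, the relator $grg^{-1}$ has axis $\ell_r$, so it equals $r^{\pm1}$. Hence $\langle r\rangle$ is normal in $\Stab(\ell_r)$. It has finite index because the action is proper.

To each axis $\ell$ of an element of $\Rel$, glue the convex hyperbolic strip
\[
[0,k/2]\times\ell,\qquad d\tau^2+\cosh^2\!\tau\,ds^2,
\]
along $\tau=0$. The result is a proper $\CAT(-1)$ space $W$ on which $G$ acts geometrically. Define $b\colon W\to\R$ to be $-\tau$ on the strips, and the distance to the union of the axes on $Y$. Choose a smooth non-decreasing function $\theta$ with $\theta(t)=t$ for $t\leq\rho/8$, with $\theta$ constant for $t\geq\rho/3$, and with $|\theta''|\leq10/\rho$. Set $f=k\,\theta(b)$.

We check that $f''\geq-1/8$ along unit speed geodesics. In $Y$, the function $b$ is locally convex where $b<\rho/2$, so $f''\geq-10k/\rho=-1/8$. In a strip, $f''\geq-k\tanh\tau\geq-1/8$. Now suppose that a geodesic passes from a strip into $Y$, meeting $\ell$ at an angle $\alpha\leq\pi/2$. The derivative of $b$ just before the crossing is $\sin\alpha$. By the triangle inequality for angles, the outgoing direction makes an angle at least $\alpha$ with both directions of $\ell$. By comparison, the derivative of $b$ just after the crossing is at least $\sin\alpha$. So $f$ has no concave corner there.

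By (III), the space $W'=e^f\cdot W$ has curvature bounded above by a negative constant. On a strip its metric is $d\sigma^2+j^2ds^2$, where $d\sigma=e^{-k\tau}d\tau$ and $j=e^{-k\tau}\cosh\tau$. We have
\[
\frac{dj}{d\sigma}=\sinh\tau-k\cosh\tau,\qquad\frac{d^2j}{d\sigma^2}>0,
\]
and $dj/d\sigma\leq-k/2$ at $\tau=k/2$. The quotient of the strip along $\ell_r$ by $\langle r\rangle$ is thus an annulus with metric $d\sigma^2+J(\sigma)^2d\vartheta^2$, $\vartheta\in\R/2\pi\mathbb Z$, where $J=|r|_Y\,j/2\pi$. At its free boundary, $J'\leq-Lk/4\pi=-2$.

Extend $J$ smoothly, with $J''/J$ bounded below by a positive constant, until it vanishes with slope less than $-1$. We may take it to be a multiple of a hyperbolic sine near its zero. This extends the annulus to a disc $D_r$ whose centre has cone angle greater than $2\pi$, and whose curvature is bounded above by a negative constant. The finite group $\Stab(\ell_r)/\langle r\rangle$ acts on $D_r$ by isometries.

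Remove the free boundaries of the strips from $W'$, and consider the quotient orbispace by $G$. For each orbit of axes, glue to it the quotient orbispace of the interior of $D_r$ by $\Stab(\ell_r)/\langle r\rangle$. The gluing is along their common open subset, the quotient of the open strip by $\Stab(\ell_r)$. We obtain a compact Hausdorff orbispace with finite isotropy groups and with curvature at most $-c$ for some $c>0$. By van Kampen's theorem, its fundamental group is $G/\ncl{\Rel}$. By (IV), this group acts geometrically on a complete, locally compact $\CAT(-c)$ space. Such a space is proper, and rescaling makes it $\CAT(-1)$.\qed

\section{Proof of Corollary~\ref{cor:random}}

We only have to verify the hypothesis of Theorem~\ref{thm:main}. This is a standard counting argument (compare \cite{FW}), which we include for completeness. Let $G$ act geometrically on $X$, and let $\varepsilon<1$ be given by the theorem. Write $\|g\|$ for word length. By \cite{Coo}, $|B_n|$ is comparable to $e^{hn}$ for some $h>0$. Constants $c,C>0$ are independent of $n$ and $d$. Let $r_1,r_2,\dots$ be the random elements, and let $\Rel$ be the union of their conjugacy classes.

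Fix a base point $x_0\in X$ and a geodesic word for each $g\in G$. For $g\neq1$, let $x$ be the projection of $x_0$ to $A_g$, and put $I_g=[x,gx]$. Translation lengths are bounded below, so $[x_0,gx_0]$ passes within $C$ of both $x$ and $gx$. By the Morse lemma, $I_g$ fellow-travels the path traced in $X$ by a subword of the word for $g$. Consequently $g=ug_0u^{-1}$, with
\[
2\|u\|+\|g_0\|\leq\|g\|+C,\qquad\|g_0\|\leq C|g|_X+C .
\]
The number of $g\in B_n$ for which $\|g_0\|\leq n/2$ is $O(e^{3hn/4})$. So for $d<1/4$, with probability tending to $1$, no $r_i$ is trivial and $T(\Rel)\geq cn$.

Suppose that this holds and that $\Lambda(\Rel)+1>\varepsilon T(\Rel)$. Cut a long overlap at the endpoints of the translates of the fundamental segments. This gives indices $i,j$, segments $I\subset I_{r_i}$ and $I'\subset I_{r_j}$ of the same length $s\geq c\varepsilon n$, and an element $f\in G$ such that $fI$ is within Hausdorff distance $C$ of $I'$. If $i=j$, then $f\neq1$.

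When $i=j$, we can make $I$ and $I'$ disjoint, at the cost of changing $f$ and replacing $s$ by $s/20$. Indeed, up to bounded error, $f$ acts on $I$ as a reflection or a translation of the line $A_{r_i}$. For a reflection, or a translation by at least $s/10$, it suffices to pass to a subsegment. Otherwise $f$ moves the endpoints of $I$ by at most $s/10+C$. Since $d(x,fx)\geq2d(x,A_f)+|f|_X-C$ for all $x\in X$, for large $n$ the middle half of $I$ lies in $N_1(A_f)$, and $|f|_X\leq s/9$. We then replace $f$ by a power whose translation length lies between $s/9$ and $2s/9$, and again pass to a subsegment.

It follows that the words for $r_i$ and $r_j$ contain subwords $u$ and $u'$ of length at least $c\varepsilon n$, disjoint if $i=j$, with $u'=au^{\pm1}b$ in $G$ and $\|a\|,\|b\|\leq C$. Given $u$, there are boundedly many choices for $u'$. The rest of the word for $r_j$ has total length at most $n-c\varepsilon n$. Summing over the positions of the two subwords, we find that for given $i,j$ this event has probability $O(n^4e^{-c\varepsilon hn})$. There are $O(e^{2dhn})$ pairs $(i,j)$. Hence the corollary holds with $d_0=\min(1/4,\,c\varepsilon/2)$.\qed

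\end{document}
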